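\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Flo}{F_{\mathrm{lo}}}
\newcommand{\Fhi}{F_{\mathrm{hi}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Unconditional scattering for double power NLS]{Unconditional scattering for energy-supercritical double power Schr\"odinger equations}
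\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation with a focusing power and a higher defocusing power, which may both be energy-supercritical. We prove that finite energy weak solutions scatter in the whole mass-energy region of Duyckaerts and Phan, with no symmetry and no bound on the critical Sobolev norm. In dimensions $3$ and $4$ this holds for all mass-supercritical powers. Scattering persists across the boundary of the region, except where a soliton prevents it. At any mass, a solution that does not scatter gives rise to a solution with compact orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We are interested in the long time behavior of solutions of
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=F(u),\qquad F(u)=|u|^{p_0}u-|u|^{p_1}u,
\end{equation}
on $\R^d$, $d\geq3$, with $\frac4d<p_1<p_0$. The mass, the energy and the virial functional are defined on $\HH=H^1\cap L^{p_0+2}$ by $M(f)=\int|f|^2$ and
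\begin{align*}
E(f)&=\int|\nabla f|^2+\frac{2}{p_0+2}|f|^{p_0+2}-\frac{2}{p_1+2}|f|^{p_1+2},\\
\Phi(f)&=\int|\nabla f|^2+\frac{dp_0}{2(p_0+2)}|f|^{p_0+2}-\frac{dp_1}{2(p_1+2)}|f|^{p_1+2}.
\end{align*}
By a \emph{soliton} we mean a nonzero, nonnegative $Q\in\HH$ such that $-\Delta Q+F(Q)+\omega Q=0$ for some $\omega\in\R$. It gives the nonscattering solution $e^{i\omega t}Q$.

Let $m_c$ be the largest mass for which $E$ is nonnegative, and $\tilde m_c$ the largest mass for which $\Phi$ is nonnegative. Then $0<\tilde m_c<m_c<\infty$, see \cite{LR,DP}. For $0<m<m_c$, let
$$\ee(m)=\inf\{E(f):\ f\in\HH,\ 0<M(f)\leq m,\ \Phi(f)=0\}.$$
By \cite[Section 3]{DP}, $\ee(m)$ is infinite if $m<\tilde m_c$, and positive and finite otherwise.

Duyckaerts and Phan \cite{DP} studied the region $M<m_c$, $E<\ee(M)$, which was introduced in \cite{KOPV} for $(d,p_0,p_1)=(3,4,2)$. Under a smoothness assumption on $F$, they proved scattering in this region when $p_0\leq\frac4{d-2}$. In the energy-supercritical case $p_0>\frac4{d-2}$, their theorem has two further hypotheses. The solution must stay bounded in the critical space $\dot H^{s_0}$, $s_0=\frac d2-\frac2{p_0}$. Moreover, this bound must be known to imply scattering for the pure power equation. The first hypothesis cannot be checked on the data. For some supercritical defocusing powers it is false, since smooth solutions blow up \cite{MRRS,BCGS}.

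We remove both hypotheses by working with global weak solutions, which exist whether or not singularities form. Let
$$\rho=|u|^2,\qquad j=\im(\bar u\nabla u),\qquad \pi(z)=\frac{p_0}{p_0+2}|z|^{p_0+2}-\frac{p_1}{p_1+2}|z|^{p_1+2}.$$

\begin{definition}
A \emph{weak solution} on an interval $I$ is a distributional solution $u\in L^\infty(I,\HH)$ of \eqref{NLS}. A weak solution on $\R$ is \emph{suitable} if
\begin{equation}\label{momentum}
\partial_tj+\dv S=\tfrac12\nabla\Delta\rho,\qquad S=2\re(\nabla\bar u\otimes\nabla u)+\pi(u)\,\mathrm{Id}+\mu,
\end{equation}
for some measurable family $\mu(t)$ of measures on $\R^d$, with values in the nonnegative symmetric matrices and with bounded total mass. We write $\EE(u)=\sup_tE(u(t))$.
\end{definition}

For regular solutions, \eqref{momentum} holds with $\mu=0$ and is the local conservation of momentum. The construction of Ginibre and Velo \cite{GV} yields suitable solutions for all data (see the appendix):

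\begin{proposition}\label{P:exist}
For every $u_0\in\HH$ there is a suitable solution with $u(0)=u_0$ and $\EE(u)=E(u_0)$.
\end{proposition}

The mass of a weak solution is conserved. We say that $u$ \emph{scatters} forward (backward) in time if there is $u_\pm\in H^1$ such that
$$\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{H^s}=0\quad\text{for all }s<1.$$
The following is assumed from now on.

\begin{assumption}\label{A}
$d\geq3$ and $\frac4d<p_1<p_0$. If $d\geq5$, then $p_1\geq\frac5d$ or $p_0<\frac6{d-4}$.
\end{assumption}

This allows all exponents in dimensions $3$ and $4$. In every dimension $d\geq3$ it contains the energy-subcritical and critical ranges, as well as the supercritical exponents of \cite{DP}, for which $p_1\geq2$. Let
$$q=\frac{2(d+2)}{d},\qquad r=\frac{2(d+2)}{d-1}.$$

\begin{theorem}\label{T:main}
Every suitable solution with $0<M(u)<m_c$ and $\EE(u)<\ee(M(u))$ scatters in both time directions. Furthermore,
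\begin{equation}\label{STB}
u\in L^q(\R,L^r(\R^d))\cap L^{p_0+2+\frac2d}(\R\times\R^d).
\end{equation}
\end{theorem}

It is asked in \cite{DP} whether the threshold $\tilde m_c$ is an artifact of the method, or whether there are nonscattering solutions with mass between $\tilde m_c$ and $m_c$. Both are true. Let $m_*$ be the infimum of the masses of the suitable solutions that fail to scatter in some time direction.

\begin{theorem}\label{T:threshold}
One has $\tilde m_c<m_*<m_c$. For each $m\in[\tilde m_c,m_c)$, exactly one of the following holds:
\begin{enumerate}
\item there is a soliton $Q$ with $M(Q)\leq m$ and $E(Q)=\ee(m)$;
\item there is $\eps>0$ such that every suitable solution with $M(u)\leq m+\eps$ and $\EE(u)\leq\ee(m)+\eps$ scatters in both time directions.
\end{enumerate}
The first case occurs for all $m$ close to $m_c$.
\end{theorem}

The energy bound in Theorem \ref{T:main} is thus optimal for masses close to $m_c$.

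Our next result has no restriction on the mass. A nonzero suitable solution $w$ is called \emph{compact} if $\{w(t,\cdot+x(t)):t\in\R\}$ has compact closure in $L^2$ for some function $x(t)$.

\begin{theorem}\label{T:compact}
Let $u$ be a suitable solution that does not scatter forward in time. Then there is a compact solution $w$ with $M(w)\leq M(u)$. If $M(u)<m_c$, one can also take $\EE(w)\leq\EE(u)$. In particular, $m_*$ is the infimum of the masses of the compact solutions.
\end{theorem}

For localized data, the convergence holds in the energy norm.

\begin{proposition}\label{P:H1}
Let $u_0\in\HH$ with $|x|u_0\in L^2$, and let $u$ be a solution constructed in the proof of Proposition \ref{P:exist}. If $u$ scatters forward in time, then $\|u(t)-e^{it\Delta}u_+\|_{H^1}\to0$.
\end{proposition}

Two natural statements are not proved here. We do not show that $m_*$ is the least mass of a soliton; Theorem \ref{T:compact} only reduces this conjecture to a question on compact solutions. Nor do we obtain convergence in $H^1$ for all data in $\HH$.

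The compactness/rigidity method of Kenig and Merle \cite{KM} relies on a stability theory in a critical space, which is not available for weak solutions. We replace it by two arguments. The first is a Morawetz inequality whose multiplier solves a Monge--Amp\`ere equation with right-hand side $|u|^2$ (Proposition \ref{P:Morawetz}). Unlike the interaction Morawetz inequality of \cite{CKSTT}, it bounds the space-time integral of a power of $|u|$ larger than $p_0+2$, for every $p_0$. It implies that a solution which stays small in $L^q$ scatters. The second argument is a minimization of the mass among the solutions that emit no radiation. It gives a compact solution using only weak limits.

Let us indicate the closest earlier works. Serre \cite{Serre} used the Monge--Amp\`ere equation to bound $\iint\rho^{1/d}p$ for a gas with density $\rho$ and pressure $p$. His theorem needs a nonnegative stress tensor, and does not apply to \eqref{momentum} because of the term $\nabla\Delta\rho$ and of the focusing power. We show that the first of these terms has a good sign after integration, and that it controls the second. The computation involved is of the kind used by Kolesnikov \cite{Kol} for the regularity of transport maps. The nonradiating property of weak limits goes back to Tao \cite{Tao}.

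For $(d,p_0,p_1)=(3,4,2)$, the extension beyond the virial region is due to Killip, Murphy and Visan \cite{KMV}. We use their idea of integrating $\Phi$ over unit time intervals. Solitons with mass below $m_c$ were found in \cite{KOPV} for the same equation, and as local minimizers by Jeanjean and Lu \cite{JL}; Lemma \ref{L:soliton} is a variant of their argument. Proposition \ref{P:H1} uses the pseudo-conformal law, in the spirit of \cite{TY}.

The paper is organized as follows. Section \ref{S:prelim} contains basic facts on weak solutions, and Section \ref{S:var} the variational lemmas. The Morawetz inequality is established in Section \ref{S:Morawetz}, and the three theorems in Section \ref{S:scatt}. Propositions \ref{P:exist} and \ref{P:H1} are proved in the appendix.

\section{Preliminaries}\label{S:prelim}

\subsection{Notation}
Constants may depend on $d$, $p_0$ and $p_1$. We write $K(f)=\|\nabla f\|_2^2$. We split $F=\Flo+\Fhi$, where $\Flo(z)=F(z)1_{|z|\leq1}$, so that
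$$|\Flo(z)|\leq\min(|z|,1)^{p_1+1},\qquad|\Fhi(z)|\leq|z|^{p_0+1}1_{|z|>1}.$$
For $2\leq s\leq p_1+2$ and $\delta>0$ we have
\begin{equation}\label{young}
|z|^{p_1+2}\leq\delta|z|^{p_0+2}+C_\delta|z|^s.
\end{equation}
Taking $s=2$, we get
\begin{equation}\label{coercive}
\min(E(f),\Phi(f))\geq c\big(K(f)+\|f\|_{p_0+2}^{p_0+2}\big)-CM(f).
\end{equation}

We use two classical facts. By Lions' lemma \cite{Lions}, if $\|f\|_{H^1}\leq B$ and $\|f\|_q\geq\eta$, then $\int_{|x-y|<1}|f|^2\geq c(B,\eta)>0$ for some $y$. Hence a bounded sequence in $H^1$ that does not tend to $0$ in $L^q$ has a nonzero weak limit, after translation and extraction. By the Brezis--Lieb lemma \cite{BL}, if $f_n\rightharpoonup f$ in $\HH$, then
\begin{equation}\label{BL}
Z(f_n)=Z(f)+Z(f_n-f)+o(1),\qquad Z\in\{M,E,\Phi\}.
\end{equation}

\subsection{Weak solutions}
If $u$ is a weak solution, then $\partial_tu\in L^\infty(I,\HH')$. Thus $u$ is weakly continuous in $\HH$, and H\"older continuous in $L^2$. Testing the equation with $\chi u$, where $\chi$ is real, bounded and Lipschitz, gives
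\begin{equation}\label{mass}
\frac d{dt}\int\chi\rho=2\int\nabla\chi\cdot j.
\end{equation}
If $u$ is suitable, \eqref{momentum} can be tested, by truncation, with smooth vector fields that are bounded with all their derivatives. In particular the momentum $\int j$ is conserved. Translations, Galilean transforms and the time reversal $u\mapsto\bar u(-t)$ preserve suitable solutions.

Fix $C_1$ such that $\pi(z)+C_1|z|^2\geq\frac{p_0}{2(p_0+2)}|z|^{p_0+2}+|z|^2$. We say that a suitable solution has \emph{size at most $B$} if $\mu$ can be chosen so that the nonnegative measure $\Tr(S(t)+C_1\rho(t)\mathrm{Id})$ has mass at most $B$ for almost every $t$. The size controls the norm in $L^\infty(\R,\HH)$.

\begin{lemma}\label{L:limit}
Let $u_n$ be suitable solutions of size at most $B$. A subsequence converges to a suitable solution $u$ of size at most $B$, in $C_{\rm loc}(\R,L^2_{\rm loc})$ and weakly in $\HH$ at every time.
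\end{lemma}

\begin{proof}
The convergence follows from the theorems of Rellich and Ascoli. The bound in $L^{p_0+2}$ implies $F(u_n)\to F(u)$ in $L^1_{\rm loc}$, so $u$ is a weak solution. Also $\rho_n\to\rho$ and $j_n\to j$ as distributions. The nonnegative measures $S_n+C_1\rho_n\mathrm{Id}$ have a weak-$*$ limit, whose trace has mass at most $B$ for almost every $t$. By weak lower semicontinuity and Fatou's lemma, this limit is at least $2\re(\nabla\bar u\otimes\nabla u)+(\pi(u)+C_1\rho)\mathrm{Id}$. The difference is the required measure $\mu$.
\end{proof}

Limits of solutions are always understood in this sense, after extraction.

\subsection{Nonradiating solutions}
Let $u$ have size at most $B$, let $\phi$ be a Schwartz function, and $\phi_y=\phi(\cdot-y)$. The function $\Fhi(u(t))$ is bounded in $L^1$, and $\Flo(u(t))$ is bounded in $L^b$ with $b=\max(1,\frac2{p_1+1})$. By the dispersive inequality,
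$$\Big|\frac d{ds}\langle u(t+s),e^{is\Delta}\phi_y\rangle\Big|\leq\frac{C(B,\phi)}{(1+|s|)^{\beta}},\qquad\beta=\frac d2\min(1,p_1)>1.$$
Hence $e^{-it\Delta}u(t)$ has weak limits $u_\pm$ in $H^1$ as $t\to\pm\infty$. For all $t$, $y$ and $\pm s\geq1$,
\begin{equation}\label{rate}
\big|\langle u(t+s),e^{is\Delta}\phi_y\rangle-\langle e^{it\Delta}u_\pm,\phi_y\rangle\big|\leq C(B,\phi)|s|^{1-\beta}.
\end{equation}
We call $u$ \emph{nonradiating} if $u_+=u_-=0$. By conservation of mass, a nonradiating solution that scatters in one time direction is zero.

\begin{lemma}\label{L:nonrad}
Let $u_n$ have size at most $B$, and let $w$ be a limit of $u_n(t_n+\cdot,y_n+\cdot)$. Assume that all the $u_n$ are nonradiating, or that $u_n=u$ and $t_n\to\infty$. Then $w$ is nonradiating.
\end{lemma}

\begin{proof}
Apply \eqref{rate} to $u_n$ with $(t,y)=(t_n,y_n)$. The term $\langle e^{it_n\Delta}(u_n)_\pm,\phi_{y_n}\rangle$ is zero in the first case, and tends to zero by dispersion in the second. Thus $|\langle w(s),e^{is\Delta}\phi\rangle|\leq C|s|^{1-\beta}$ for $|s|\geq1$.
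\end{proof}

\section{Variational properties}\label{S:var}

We recall from \cite[Theorem 6]{LR} and \cite[Section 3]{DP} that $E(f)>0$ if $0<M(f)<m_c$, and that there is $Q_c\in\HH$ with $M(Q_c)=m_c$ and $E(Q_c)=0$. By \eqref{BL},
\begin{equation}\label{Elsc}
f_n\rightharpoonup f\text{ in }\HH,\quad M(f_n)\leq m<m_c\quad\Longrightarrow\quad E(f)\leq\liminf E(f_n).
\end{equation}
For $f^\lambda(x)=\lambda^{d/2}f(\lambda x)$, one has
\begin{equation}\label{dilation}
\tfrac\lambda2\tfrac d{d\lambda}E(f^\lambda)=\Phi(f^\lambda).
\end{equation}

\begin{lemma}\label{L:nonvanish}
There are $c,C>0$ such that, if $0<M(f)\leq m_c$ and $\Phi(f)\leq\frac12K(f)$, then
$$\|f\|_\HH\leq C,\qquad\|f\|_q\geq c,\qquad\|f\|_{p_1+2}\geq c.$$
\end{lemma}

\begin{proof}
By \eqref{young}, $K(f)+\|f\|_{p_0+2}^{p_0+2}\leq C\|f\|_s^s$ for $2\leq s\leq p_1+2$. The case $s=2$ gives the upper bound. If $q<s<\min(p_1+2,\frac{2d}{d-2})$, the Gagliardo--Nirenberg inequality gives $K(f)\leq CK(f)^{d(s-2)/4}$, with an exponent larger than $1$. Thus $K(f)\geq c$. The lower bounds on $\|f\|_{p_1+2}$ and $\|f\|_s$ follow, and the one on $\|f\|_q$ is obtained by interpolation.
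\end{proof}

\subsection{Sets on which the virial functional is nonnegative}
For $0<m<m_c$ and $0<e\leq\infty$, let
$$\KK(m,e)=\{f\in\HH:\ M(f)\leq m,\ E(f)\leq e\}.$$
We say that $(m,e)$ is \emph{admissible} if $\Phi\geq0$ on $\KK(m,e)$. The pair $(\tilde m_c,\infty)$ is admissible, and so is every pair with $e\leq\ee(m)$. Indeed, if $\Phi(f)<0$, there is a smallest $\lambda>1$ such that $\Phi(f^\lambda)=0$, and \eqref{dilation} gives $E(f)>E(f^\lambda)\geq\ee(M(f))$.

\begin{lemma}\label{L:lsc}
Let $(m,e)$ be admissible and $f_n\in\KK(m+\frac1n,e+\frac1n)$. Then $\ell=\liminf\Phi(f_n)\geq0$. If $\ell<\infty$ and $f_n\rightharpoonup f\neq0$ in $L^2$, then $f\in\KK(m,e)$ and $\Phi(f)\leq\ell$.
\end{lemma}

\begin{proof}
We start with the second assertion. We can assume $\Phi(f_n)\to\ell$, so that $f_n\rightharpoonup f$ in $\HH$ by \eqref{coercive}. Then $f\in\KK(m,e)$ by \eqref{Elsc}. Since $M(f)>0$ and $E(f)>0$, \eqref{BL} shows that $f_n-f\in\KK(m,e)$ for large $n$. Thus $\Phi(f_n-f)\geq0$, and $\Phi(f)\leq\ell$.

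If $\ell<0$, Lemma \ref{L:nonvanish} gives a nonzero weak limit $f$ after translation and extraction. Then $0\leq\Phi(f)\leq\ell$, which is absurd.
\end{proof}

\begin{lemma}\label{L:zero}
Let $(m,e)$ be admissible and $f\in\KK(m,e)$ with $\Phi(f)=0$. Then $f=\zeta|f|$ for a constant $\zeta$ of modulus one.
\end{lemma}

\begin{proof}
Let $R=|f|$. Then $R\in\KK(m,e)$ and $0\leq\Phi(R)\leq\Phi(f)=0$. Hence $K(R)=K(f)$, that is $\nabla f=\frac fR\nabla R$ almost everywhere on $\{R>0\}$. By the chain rule, for every smooth real function $\chi$ on the unit circle, $\chi(f/R)R$ is in $H^1$ and has gradient $\chi(f/R)\nabla R$. By bounded pointwise approximation, this also holds when $\chi$ is the indicator function of an open arc.

If $f/R$ is not constant on $\{R>0\}$, we obtain in this way $R=R_1+R_2$, where $R_1,R_2\in\HH$ are nonzero and $R_1R_2=0$. The functionals $M$, $E$ and $\Phi$ are additive on this decomposition. Therefore $M(R_k)<m$, $E(R_k)<e$ and $\Phi(R_k)=0$ for $k=1,2$. For $\lambda>1$ close to $1$, the function $R_1(\cdot/\lambda)$ is then in $\KK(m,e)$. But $\Phi(R_1(\cdot/\lambda))=(\lambda^{d-2}-\lambda^d)K(R_1)<0$, a contradiction.
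\end{proof}

\subsection{Solitons}
If $Q$ is a soliton, testing its equation with $(Q-A)_+$ for large $A$ shows that $Q$ is bounded. Thus $Q\in H^2$, and $e^{i\omega t}Q$ is a suitable solution with $\mu=0$.

\begin{lemma}\label{L:soliton}
\begin{enumerate}
\item No soliton satisfies $M(Q)\leq\tilde m_c$ and $\Phi(Q)=0$.
\item For $m<m_c$ close to $m_c$, there is a soliton with $M(Q)\leq m$ and $E(Q)=\ee(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Such a soliton minimizes $\Phi$ at fixed mass, so that for some $\lambda\in\R$,
$$-\Delta Q+\tfrac{dp_0}4Q^{p_0+1}-\tfrac{dp_1}4Q^{p_1+1}+\lambda Q=0.$$
Subtracting the equation of $Q$, we see that $Q$ takes finitely many values. Since $Q\in H^1$, it is zero.

(ii) By Lemma \ref{L:nonvanish}, there is $\kappa>0$ such that $\|f\|_{p_1+2}\geq2\kappa$ whenever $0<M(f)\leq m_c$ and $\Phi(f)=0$. By \eqref{dilation}, this applies to every $f$ with $0<M(f)\leq m_c$ and $E(f)=0$, and in particular to $Q_c$.

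We minimize $E$ under the constraints $M(f)\leq m$ and $\|f\|_{p_1+2}\geq\kappa$. By rearrangement, we can consider only radial nonnegative functions. Minimizing sequences are bounded in $\HH$, and thus precompact in $L^{p_1+2}$. Hence there is a radial minimizer $f_m\geq0$.

Testing with $\sqrt{m/m_c}\,Q_c$, we see that $E(f_m)\to0$ as $m\to m_c$. Every weak limit $f$ of $f_m$ is a strong limit in $L^{p_1+2}$, and satisfies $0<M(f)\leq m_c$ and $E(f)=0$. Consequently $\|f_m\|_{p_1+2}>\kappa$ for $m$ close to $m_c$. The second constraint is then inactive, so $f_m$ is a soliton, and $\Phi(f_m)=0$ by \eqref{dilation}. All the functions in the definition of $\ee(m)$ satisfy both constraints, so $E(f_m)=\ee(m)$.
\end{proof}

\section{A Morawetz inequality}\label{S:Morawetz}

Fix $C_0$ such that $\pi(z)\geq\frac{p_0}{2(p_0+2)}|z|^{p_0+2}$ for $|z|\geq C_0$, and let $h(z)=|z|^{2+\frac32p_1}1_{|z|\leq C_0}$. Then
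\begin{equation}\label{pressure}
\pi(z)\geq c|z|^{p_0+2}-C|z|^{2/3}h(z)^{2/3}.
\end{equation}

\begin{proposition}\label{P:Morawetz}
Let $u$ be a suitable solution of mass $M>0$, and $I$ a compact interval. Then
\begin{multline}\label{Morawetz}
\int_I\Big(M^{-\frac2d}\|u(t)\|_r^q+M^{-\frac1d}\int|u(t)|^{p_0+2+\frac2d}\Big)dt\\
\leq CM^{1/2}\sup_{t\in I}\|\nabla u(t)\|_2+C\int_I\int h(u).
\end{multline}
\end{proposition}

The right-hand side is finite, since $h(z)\leq C|z|^2$.

We work on the torus $\T=\R^d/L\mathbb Z^d$, and let $L\to\infty$ at the end. By \cite{Li}, for every smooth positive function $f$ on $\T$ with mean $1$, there is a unique smooth $\varphi$ on $\T$ with mean $0$ such that
$$\mathrm{Id}+D^2\varphi>0,\qquad\det(\mathrm{Id}+D^2\varphi)=f.$$
We call $\varphi$ the \emph{potential} of $f$. By the implicit function theorem, it is a $C^1$ function of $f$ in H\"older spaces. Since $\varphi$ is periodic and $\partial_i^2\varphi\geq-1$, we have $|\partial_i\varphi|\leq L$.

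\begin{lemma}\label{L:MA}
Let $\varrho$ be smooth and positive on $\T$, with $\int_\T\varrho=M$. Let $\varphi$ be the potential of $L^d\varrho/M$ and $A=\mathrm{Id}+D^2\varphi$. Define
$$\Gamma=-\int_\T\varrho\,A:D^2\log\varrho,\qquad\Lambda=\int_\T\varrho\Tr A^3.$$
Then $\Gamma\geq0$ and
\begin{equation}\label{MA}
\Lambda+L^3M^{-\frac2d}\|\varrho\|_{L^{r/2}(\T)}^{q/2}\leq C(M+L^2\Gamma).
\end{equation}
\end{lemma}

\begin{proof}
Denote by $A^{ab}$ the entries of $A^{-1}$. The matrix $\varrho A^{-1}$ is a constant multiple of the cofactor matrix of $A$, and is thus divergence free. Differentiating the Monge--Amp\`ere equation, with summation on repeated indices, we get
$$\partial_i\log\varrho=A^{ab}\varphi_{abi},\qquad\partial_i\partial_k\log\varrho=A^{ab}\varphi_{abik}-A^{ac}A^{be}\varphi_{abi}\varphi_{cek}.$$
An integration by parts gives $\Gamma=\int_\T\varrho\,\GG$, where
$$\GG=A^{ab}\varphi_{ika}\varphi_{ikb}+A_{ik}A^{ac}A^{be}\varphi_{abi}\varphi_{cek}.$$
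At a given point, choose orthonormal coordinates in which $A$ is diagonal, with eigenvalues $\lambda_i>0$. Then
$$\GG=\sum_{i,k,l}\varphi_{ikl}^2\Big(\frac1{\lambda_l}+\frac{\lambda_i}{\lambda_k\lambda_l}\Big),\qquad
\big(\dv(\varrho A^2)\big)_i=\varrho\sum_k\varphi_{ikk}\Big(\frac{\lambda_i^2}{\lambda_k}+\lambda_k+\lambda_i\Big).$$
In particular $\Gamma\geq0$. Since $|\varphi_{ikk}|\leq(\lambda_k\GG)^{1/2}$ and $|\varphi_{ikk}|/\lambda_k\leq(\GG/\lambda_i)^{1/2}$, we also have
$$|\dv(\varrho A^2)|\leq C\varrho\,(\Tr A^3)^{1/2}\GG^{1/2}.$$
Therefore, for any potential $\psi$,
\begin{equation}\label{test}
\begin{split}
\int_\T\varrho A^2:(\mathrm{Id}+D^2\psi)&=\int_\T\varrho\Tr A^2-\int_\T\dv(\varrho A^2)\cdot\nabla\psi\\
&\leq CM^{1/3}\Lambda^{2/3}+CL\Lambda^{1/2}\Gamma^{1/2}.
\end{split}
\end{equation}
The choice $\psi=\varphi$ yields $\Lambda\leq C(M+L^2\Gamma)$. The right-hand side of \eqref{test} is thus at most $C(M+L^2\Gamma)$.

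Next, let $\psi$ be the potential of $f=L^d\varrho^{r/2}/\int_\T\varrho^{r/2}$. By the inequality between arithmetic and geometric means, the left-hand side of \eqref{test} is at least
$$d\int_\T\varrho(\det A)^{\frac2d}f^{\frac1d}=dL^3M^{-\frac2d}\Big(\int_\T\varrho^{r/2}\Big)^{1-\frac1d}.$$
Since $r(1-\frac1d)=q$, this proves \eqref{MA}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Morawetz}]
\emph{Step 1. Periodization.}
Let $\eta$ be the heat kernel of $\T$ at time $\eps$. For a finite measure $f$ on $\R^d$, let $[f](x)=\int_{\R^d}\eta(x-y)\,df(y)$. We set
$$\varrho=[\rho],\qquad J=[j],\qquad\Sigma=[S]-\tfrac12D^2\varrho.$$
These functions are smooth on $\T$, and $\varrho>0$. By \eqref{mass} and \eqref{momentum},
$$\partial_t\varrho+2\dv J=0,\qquad\partial_tJ+\dv\Sigma=0.$$
In time, $J$ is Lipschitz and $\varrho$ is $C^1$, with values in every $C^k(\T)$.

For $\xi\in\R^d$, we have $[\bar u\,\xi\cdot\nabla u]=\frac12\xi\cdot\nabla\varrho+i\xi\cdot J$. By the Cauchy--Schwarz inequality, the square of its modulus is at most $\varrho\,[|\xi\cdot\nabla u|^2]$. Since $\mu\geq0$, we deduce the inequality of symmetric matrices
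\begin{equation}\label{stress}
\Sigma\geq\frac{2J\otimes J}{\varrho}-\frac12\varrho D^2\log\varrho+[\pi(u)]\,\mathrm{Id}.
\end{equation}

\emph{Step 2. The monotonicity formula.}
Let $\varphi(t)$, $A(t)$, $\Gamma(t)$ and $\Lambda(t)$ be given by Lemma \ref{L:MA}, and
$$V(t)=\int_\T\nabla\varphi\cdot J.$$
Then $|V|\leq CLM^{1/2}\|\nabla u\|_2$, and for almost every $t$,
$$V'=\int_\T\nabla\partial_t\varphi\cdot J+\int_\T(A-\mathrm{Id}):\Sigma.$$
Differentiating the Monge--Amp\`ere equation in time gives $\dv(\varrho A^{-1}\nabla\partial_t\varphi)=-2\dv J$. Hence
$$Y:=\int_\T\varrho A^{-1}\nabla\partial_t\varphi\cdot\nabla\partial_t\varphi=-2\int_\T\nabla\partial_t\varphi\cdot J\leq2Y^{1/2}\Big(\int_\T\frac{AJ\cdot J}{\varrho}\Big)^{1/2}.$$
It follows that $\int_\T\nabla\partial_t\varphi\cdot J\geq-2\int_\T AJ\cdot J/\varrho$, which is exactly compensated by the first term in \eqref{stress}. If $u$ has size at most $B$, then $\int_\T\Tr\Sigma\leq B$, and we obtain
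\begin{equation}\label{mono}
V'\geq\frac12\Gamma+\int_\T[\pi(u)]\Tr A-B.
\end{equation}

\emph{Step 3. The nonlinear terms.}
We use \eqref{pressure}. For the positive part, $\Tr A\geq d(\det A)^{1/d}=dLM^{-1/d}\varrho^{1/d}$. For the negative part, H\"older's inequality gives $[|u|^{2/3}h(u)^{2/3}]\leq\varrho^{1/3}[h(u)]^{2/3}$. Thus, for $\delta>0$,
$$\int_\T[|u|^{2/3}h(u)^{2/3}]\Tr A\leq C\Lambda^{1/3}\Big(\int h(u)\Big)^{2/3}\leq\delta L^{-2}\Lambda+C_\delta L\int h(u).$$
Taking $\delta$ small, we deduce from \eqref{MA} and \eqref{mono} that
$$\frac{V'}L\geq cM^{-\frac2d}\|\varrho\|_{L^{r/2}(\T)}^{q/2}+cM^{-\frac1d}\int_\T\varrho^{\frac1d}[|u|^{p_0+2}]-C\int h(u)-\frac BL-\frac{CM}{L^3}.$$
We integrate over $I$. If $f\in L^1(\R^d)$ is nonnegative, then as $\eps\to0$, $[f]$ converges almost everywhere to the periodization of $f$, which is at least $f$ on $[-\frac L2,\frac L2]^d$. Letting $\eps\to0$ and then $L\to\infty$, we obtain \eqref{Morawetz} by Fatou's lemma.
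\end{proof}

\section{Scattering}\label{S:scatt}

\subsection{A scattering criterion}

\begin{proposition}\label{P:criterion}
For every $B$ there is $\eta>0$ with the following property. Let $u$ be a suitable solution of size at most $B$ such that $\|u(t)\|_q\leq\eta$ for all $t\geq T$. Then $u$ scatters forward in time, and on $[T,\infty)$,
\begin{equation}\label{tail}
u\in L^q_tL^r_x\cap L^{2+\frac6d}_{t,x}\cap L^{p_0+2+\frac2d}_{t,x}.
\end{equation}
\end{proposition}

Conversely, if $u$ scatters forward in time, then $\|u(t)\|_q\to0$, so that \eqref{tail} holds for large $T$.

\begin{proof}
\emph{Step 1. Space-time bounds.}
Let $\sigma=\frac32(dp_1-4)>0$. By H\"older's inequality,
$$\int h(u)\leq\|u\|_r^q\Big(\int_{|u|\leq C_0}|u|^{2+\sigma}\Big)^{1/d}.$$
For every $\delta>0$, the last integral is at most $\delta^\sigma M(u)+C\delta^{-4/d}\|u\|_q^q$. It is thus as small as we wish if $\eta$ is small. On compact intervals $I\subset[T,\infty)$, the last term of \eqref{Morawetz} can then be absorbed by the left-hand side, which is finite. Since $\int|u|^{2+6/d}\leq M^{1/d}\|u\|_r^q$, we obtain \eqref{tail}. In particular, on $[T,\infty)$,
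\begin{equation}\label{Fhi}
\Fhi(u)\in L^a_{t,x}\quad\text{for }1\leq a\leq a_0:=\frac{p_0+2+2/d}{p_0+1}.
\end{equation}

We claim that $\Flo(u)$ belongs to a dual Strichartz space on $[T,\infty)$. This is enough to conclude. Indeed, let $P_N$, $N\in\{1,2,4,\dots\}$, be the inhomogeneous Littlewood--Paley projections. By \eqref{Fhi} and Bernstein's inequality, $P_N\Fhi(u)\in L^1_tL^2_x$. By the Strichartz estimates \cite{KT}, $P_Ne^{-it\Delta}u(t)$ converges in $L^2$ for each $N$. Since $u$ is bounded in $H^1$, it scatters.

By Assumption \ref{A}, one of the two following steps applies.

\emph{Step 2. The case $p_1\geq5/d$.}
Here $|\Flo(u)|\leq|u|^{1+5/d}$, and H\"older's inequality gives
$$\big\||u|^{1+5/d}\big\|_{\frac{2d}{d+2}}^2\leq M^{3/d}\|u\|_r^q.$$
Thus $\Flo(u)\in L^2_tL_x^{2d/(d+2)}$, which proves the claim.

\emph{Step 3. The case $(d-4)p_0<6$.}
This condition means that $a_0>2-\frac4d$. Let $q'=\frac{2(d+2)}{d+4}$, and fix $a$ such that
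$$\max\big(1,2-\tfrac4d\big)<a<\min(a_0,q').$$
Let $L^a_tL^b_x$ be the dual Strichartz space with time exponent $a$. Then $b>a$, and
$$\|P_Nf\|_{L^a_tL^b_x}\leq CN^\gamma\|f\|_{L^a_{t,x}},\qquad\gamma=\frac{d+2}a-\frac{d+4}2.$$
Until the end of the proof, constants may depend on $u$, but not on the compact interval $I\subset[T,\infty)$.

By \eqref{Fhi}, we can divide $I$ into at most $CN^{(1+\gamma)a}$ intervals on which $\|\Fhi(u)\|_{L^a_{t,x}}\leq N^{-1-\gamma}$. Since $\|P_Nu(t)\|_2\leq C/N$, the Strichartz estimates give, on each of them,
$$\|P_Nu\|_{L^q_{t,x}}\leq CN^{-1}+C\|P_N\Flo(u)\|_{L^{q'}_{t,x}}.$$
We sum the $q$-th powers. Using $q>q'$ and $(1+\gamma)a/q=\frac d4(2-a)<1$, we find $\delta>0$ such that
$$\|P_Nu\|_{L^q(I\times\R^d)}\leq CN^{-\delta}+C\|P_N\Flo(u)\|_{L^{q'}(I\times\R^d)}.$$
As $q'\leq2\leq q$, the Littlewood--Paley inequality yields
$$\|u\|_{L^q(I\times\R^d)}\leq C+C\|\Flo(u)\|_{L^{q'}(I\times\R^d)}.$$
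Since $(p_1+1)q'>q$, we also have, for a small $\theta>0$,
$$\iint|\Flo(u)|^{q'}\leq\Big(\iint|u|^q\Big)^{1-\theta}\Big(\iint|u|^{2+\frac6d}\Big)^\theta.$$
By \eqref{tail}, the last factor is small if $I\subset[T',\infty)$ with $T'$ large. The norm $\|u\|_{L^q(I\times\R^d)}$ is finite and depends continuously on $I$. A continuity argument shows that $u\in L^q([T',\infty)\times\R^d)$. Hence $\Flo(u)\in L^{q'}([T,\infty)\times\R^d)$, as claimed.
\end{proof}

\subsection{Existence of a compact solution}

\begin{lemma}\label{L:lower}
If $w$ is a nonzero nonradiating suitable solution, then $\inf_t\|w(t)\|_q>0$.
\end{lemma}

\begin{proof}
Let $\eta$ be given by Proposition \ref{P:criterion} for the size of $w$. Since $w$ does not scatter, the closed set $\{t:\|w(t)\|_q\geq\eta\}$ is not empty. Assume $\|w(t_n)\|_q\to0$, and let $s_n$ be a point of this set closest to $t_n$. Extracting and reversing time if necessary, we can assume $s_n<t_n$.

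By Lions' lemma and Lemma \ref{L:nonrad}, there are $y_n$ such that $w(s_n+\cdot,y_n+\cdot)$ has a nonzero nonradiating limit $v$. If $t_n-s_n\to\tau<\infty$, then $v(\tau)=0$, which contradicts the conservation of mass. If $t_n-s_n\to\infty$, then $\|v(t)\|_q\leq\eta$ for all $t\geq0$. Thus $v$ scatters, and $v=0$ again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:compact}]
Let $u$ have size at most $B$. Let $\NN$ be the set of nonzero nonradiating suitable solutions $w$ of size at most $B$ such that $M(w)\leq M(u)$. If $M(u)<m_c$, we also require $\EE(w)\leq\EE(u)$. By Lemmas \ref{L:limit} and \ref{L:nonrad} and by \eqref{Elsc}, any nonzero limit of translates of elements of $\NN$ is in $\NN$.

By Proposition \ref{P:criterion}, there are $t_n\to\infty$ such that $\|u(t_n)\|_q\geq\eta$. For some $y_n$, the sequence $u(t_n+\cdot,y_n+\cdot)$ has a nonzero limit. This limit is in $\NN$, by the same lemmas. Hence $\NN$ is not empty.

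Each element of $\NN$ has $L^q$ norm at least $\eta$ at some time, because it does not scatter. After translations, a minimizing sequence for $M$ on $\NN$ has therefore a nonzero limit. This limit $w$ has minimal mass in $\NN$.

By Lemma \ref{L:lower} and Lions' lemma, there are $c>0$ and $x(t)$ such that $\int_{|x-x(t)|<1}|w(t)|^2\geq c$ for all $t$. For any sequence $t_n$, a limit $v$ of $w(t_n+\cdot,x(t_n)+\cdot)$ is nonzero, and thus belongs to $\NN$. By minimality, $M(v)=M(w)$. The weak convergence of $w(t_n,x(t_n)+\cdot)$ to $v(0)$ is therefore strong in $L^2$, and $w$ is compact.

Finally, the $L^q$ norm of a compact solution is bounded from below, so that such a solution does not scatter. Together with time reversal, this gives the assertion on $m_*$.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{P:rigid}
Let $(m,e)$ be admissible. Assume that no soliton $Q\in\KK(m,e)$ satisfies $\Phi(Q)=0$. Then there is $\eps\in(0,m_c-m)$ such that no compact solution satisfies $M(w)\leq m+\eps$ and $\EE(w)\leq e+\eps$.
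\end{proposition}

\begin{proof}
\emph{Step 1. Positivity on unit intervals.}
We claim that there is $\eps\in(0,m_c-m)$ such that every nonzero weak solution $v$ on $[0,1]$ with values in $\KK(m+\eps,e+\eps)$ satisfies
\begin{equation}\label{unit}
\Phi(v(0))\leq\tfrac12K(v(0))\quad\Longrightarrow\quad\int_0^1\Phi(v(t))\,dt\geq\eps.
\end{equation}
Otherwise, let $v_n$ be a counterexample for $\eps=1/n$. By Lemma \ref{L:nonvanish}, we can assume after translation that $v_n(0)$ has a nonzero weak limit. By \eqref{coercive}, $v_n$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x\cap L^{p_0+2}_{t,x}$. By the equation, $\partial_tv_n$ is bounded in $L^a_tH^{-k}_x$, for $a=\frac{p_0+2}{p_0+1}>1$ and $k$ large.

By the theorems of Ascoli and Aubin--Lions, a subsequence converges weakly in $L^2$ at each time, and strongly in $L^2_{\rm loc}([0,1]\times\R^d)$. The limit $v$ is weakly continuous in $L^2$ and solves \eqref{NLS}. Since $v(0)\neq0$, there is $\tau>0$ such that $v(t)\neq0$ on $[0,\tau]$.

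The functions $\Phi(v_n(t))$ are uniformly bounded from below, so Fatou's lemma gives $\int_0^1\liminf\Phi(v_n(t))\,dt\leq0$. By Lemma \ref{L:lsc}, for almost every $t\in[0,\tau]$,
$$v(t)\in\KK(m,e),\qquad\Phi(v(t))=0.$$
By \eqref{coercive}, $v$ is a weak solution on $[0,\tau]$. By Lemma \ref{L:zero}, its momentum density vanishes. Thus $Q=|v(t)|$ does not depend on $t$, by \eqref{mass}, and $v(t)=\zeta(t)Q$ with $\zeta$ Lipschitz of modulus one. The equation becomes $\Delta Q-F(Q)=-i\bar\zeta\zeta'Q$, where $-i\bar\zeta\zeta'$ is real. Hence $Q$ is a soliton in $\KK(m,e)$ with $\Phi(Q)=0$. This contradiction proves \eqref{unit}.

\emph{Step 2. Positivity of the localized virial.}
Let $w$ be a compact solution with $M(w)\leq m+\eps$ and $\EE(w)\leq e+\eps$. After a Galilean transform, which does not increase the energy, we can assume $\int j=0$. We also assume $x(0)=0$.

Let $\Omega$ be the set of limits $v$ of sequences $w_n=w(t_n+\cdot,x(t_n)+\cdot)$. By compactness, $M(v)=M(w)$. Thus $w_n(s)\to v(s)$ in $L^2$ for every $s$, and by interpolation in $L^q$ and $L^{p_1+2}$. Since $\|w(t)\|_q$ is bounded from below, there is $\kappa>0$ such that $K(v(s))\geq2\kappa$ for all $v\in\Omega$ and all $s$. By \eqref{Elsc}, $v$ takes its values in $\KK(m+\eps,e+\eps)$.

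By \eqref{unit}, $\Phi(v(t))\geq\kappa$ outside the closed set
$$Z=\Big\{t:\int_t^{t+1}\Phi(v(s))\,ds\geq\eps\Big\}.$$
We cover $Z\cap[0,\infty)$ by disjoint intervals $[\tau_k,\tau_k+1)$, taking for $\tau_k$ the first point of this set that is not yet covered. Since $\Phi\geq-C$, this gives
$$\int_0^T\Phi(v(s))\,ds\geq\min(\eps,\kappa)(T-1)-C.$$
We fix $T_0$ such that $\int_0^{T_0}\Phi(v(s))\,ds\geq2$ for all $v\in\Omega$. Let
$$\Phi_R(f,y)=\int_{|x-y|<R}\Big(|\nabla f|^2+\frac{dp_0}{2(p_0+2)}|f|^{p_0+2}\Big)-\frac{dp_1}{2(p_1+2)}\int_{\R^d}|f|^{p_1+2}.$$
Then there is $R$ such that
\begin{equation}\label{window}
\forall t\in\R,\qquad\int_t^{t+T_0}\Phi_R(w(s),x(t))\,ds\geq1.
\end{equation}
Indeed, otherwise \eqref{window} fails for some $t_n$ and $R_n\to\infty$. By Fatou's lemma and the strong convergence in $L^{p_1+2}$, the corresponding limit $v\in\Omega$ satisfies $\int_0^{T_0}\Phi(v(s))\,ds\leq1$.

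\emph{Step 3. Control of the center.}
We follow \cite{DHR}. The quantity $X_T=\sup_{[0,T]}|x(t)|$ is finite, because $w\in C(\R,L^2)$. Given $\delta>0$, choose $R_\delta$ such that $\int_{|x-x(t)|>R_\delta}\rho\leq\delta^2$ for all $t$. Let $\theta$ be the projection of $\R^d$ on the closed ball of center $0$ and radius $X_T+R_\delta$. By \eqref{mass} and $\int j=0$, we have on $[0,T]$
$$\Big|\frac d{dt}\int\theta\rho\Big|=2\Big|\int(D\theta-\mathrm{Id})j\Big|\leq C\delta.$$
Furthermore,
$$\Big|\int\theta\rho-M(w)x(t)\Big|\leq M(w)R_\delta+2(X_T+R_\delta)\delta^2.$$
For small $\delta$, these bounds give $X_T\leq C\delta T+C_\delta$. Thus $X_T=o(T)$ as $T\to\infty$.

\emph{Step 4. End of the proof.}
Let $a$ be a smooth function equal to $|x|^2/2$ on the unit ball, such that $0\leq D^2a\leq\mathrm{Id}$ and all the derivatives of $\nabla a$, including $\nabla a$ itself, are bounded. Let $a_L=L^2a(\cdot/L)$. By \eqref{momentum} and $\mu\geq0$, whenever $|y|+R\leq L$,
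$$\frac d{ds}\int\nabla a_L\cdot j=\int D^2a_L:S-\frac12\int\rho\,\Delta^2a_L\geq2\Phi_R(w(s),y)-\frac C{L^2}.$$
Take $T=kT_0$ and $L=X_T+R+\sqrt T$. Integrating on $[0,T]$, and using \eqref{window} on each of the $k$ intervals of length $T_0$, we obtain
$$\frac{2T}{T_0}\leq CL+\frac{CT}{L^2}=o(T).$$
This is impossible for large $k$.
\end{proof}

\subsection{Proof of the main results}
By Theorem \ref{T:compact} and time reversal, if $(m,e)$ satisfies the assumptions of Proposition \ref{P:rigid}, then
\begin{equation}\label{concl}
\text{every suitable $u$ with $M(u)\leq m+\eps$, $\EE(u)\leq e+\eps$ scatters in both directions.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $(m,e)=(M(u),\EE(u))$. Since $0<e<\ee(m)$, this pair is admissible, and $\Phi$ does not vanish on $\KK(m,e)\setminus\{0\}$. Thus $u$ scatters by \eqref{concl}. The bound \eqref{STB} follows from \eqref{tail} near $t=\pm\infty$, and from \eqref{Morawetz} on compact intervals.
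\end{proof}

\begin{proof}[Proof of Theorem \ref{T:threshold}]
By Lemma \ref{L:soliton}(i), \eqref{concl} applies to $(\tilde m_c,\infty)$, so that $m_*>\tilde m_c$. Lemma \ref{L:soliton}(ii) gives $m_*<m_c$, as well as the last assertion of the theorem.

Let $m\in[\tilde m_c,m_c)$. A soliton $Q\in\KK(m,\ee(m))$ with $\Phi(Q)=0$ must satisfy $E(Q)=\ee(m)$. Hence, if (i) fails, \eqref{concl} applies to $(m,\ee(m))$ and gives (ii). Since solitons do not scatter, (i) and (ii) exclude each other.
\end{proof}

\appendix
\section{Solutions obtained by truncation}

\begin{proof}[Proof of Proposition \ref{P:exist}]
Let $p=\min(p_0,\frac4{d-1})\in(\frac4d,\frac4{d-2})$. For large $n$, let
$$F_n(z)=F(z)\text{ if }|z|\leq n,\qquad F_n(z)=\frac{F(n)}{n^{p+1}}|z|^pz\text{ if }|z|\geq n,$$
and
$$G_n(z)=2\int_0^{|z|}F_n(s)\,ds,\qquad\pi_n(z)=|z|F_n(|z|)-G_n(z).$$
For large $s$ we have $p+1\leq sF_n'(s)/F_n(s)\leq C$. It follows that there is $A$, independent of $n$, such that for $|z|\geq A$,
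\begin{equation}\label{Gn}
0\leq\big(1+\tfrac2d\big)G_n(z)\leq|z|F_n(|z|)\leq CG_n(z)\leq C|z|^{p_0+2}.
\end{equation}

The equation with nonlinearity $F_n$ is energy-subcritical. It has a global solution $u_n\in C(\R,H^1)$ with data $u_0$, which conserves the mass and the energy $\int|\nabla u_n|^2+G_n(u_n)$. It satisfies \eqref{momentum} with $\pi_n$ in place of $\pi$ and $\mu=0$; see \cite{Caz}. The energy of $u_n$ tends to $E(u_0)$ by dominated convergence.

By \eqref{Gn}, $u_n$ is bounded in $H^1$, and $|u_nF_n(u_n)|+|\pi_n(u_n)|$ is bounded in $L^1$, uniformly in $t$. In particular $F_n(u_n)$ is locally equi-integrable. As in Lemma \ref{L:limit}, a subsequence converges, in $C_{\rm loc}(\R,L^2_{\rm loc})$ and weakly in $H^1$ at each time, to a solution $u$ of \eqref{NLS}.

The functions $G_n(z)+C|z|^2$ and $\pi_n(z)+C|z|^2$ are nonnegative for a large $C$. By Fatou's lemma, $u\in L^\infty(\R,\HH)$, and $u$ is suitable by the argument of Lemma \ref{L:limit}. Since $M(u(t))=M(u_0)=M(u_n(t))$, we have $u_n(t)\to u(t)$ in $L^2$ for every $t$. Fatou's lemma then gives $E(u(t))\leq E(u_0)$.
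\end{proof}

\begin{proof}[Proof of Proposition \ref{P:H1}]
Let $\mathcal J=x+2it\nabla$ and $k(t)=\|u(t)\|_q^q$. Since $u$ scatters, $k(t)\to0$. By \eqref{tail} and the inequality $k\leq M^{1/3}(\int|u|^{2+6/d})^{2/3}$, we have $k\in L^{3/2}(0,\infty)$.

The solutions $u_n$ satisfy the pseudo-conformal law \cite{Caz}
$$\frac d{dt}\Big(\|\mathcal Ju_n\|_2^2+4t^2\int G_n(u_n)\Big)=4t\int\big(2G_n(u_n)-d\pi_n(u_n)\big).$$
By \eqref{Gn}, both $-G_n(z)$ and $2G_n(z)-d\pi_n(z)$ are at most $C|z|^q$. Since $u_n(t)\to u(t)$ in $L^q$, we get
$$\|\mathcal Ju(t)\|_2^2\leq\|xu_0\|_2^2+Ct^2k(t)+C\int_0^tsk(s)\,ds.$$
Thus $b(t)=\|\mathcal Ju(t)\|_2/t$ satisfies $b(t)^2\leq C(k(t)+t^{-2/3})$ for $t\geq1$. Consequently
\begin{equation}\label{b}
\lim_{t\to\infty}b(t)=0,\qquad\int_1^\infty b(t)\frac{dt}t<\infty.
\end{equation}

Let $\chi(y)=(|y|-R)_+$ and $N_R(t)=\|\chi(x/t)u(t)\|_2$. The function $xu$ is locally bounded in time with values in $L^2$, so \eqref{mass} extends to the weight $\chi(x/t)^2$. Since $x\rho-2tj=\re(\bar u\mathcal Ju)$,
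$$\Big|\frac d{dt}N_R^2\Big|=\frac2{t^2}\Big|\int(\chi\nabla\chi)\Big(\frac xt\Big)\cdot(x\rho-2tj)\Big|\leq\frac{2b(t)}tN_R.$$
Hence $\sup_{t\geq T}N_R(t)\leq N_R(T)+\int_T^\infty b(t)\,dt/t$. Taking $T$ large and then $R$ large, we deduce from \eqref{b} that
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{t\to\infty}N_R(t)=0.
\end{equation}

By the scattering in $L^2$ and the asymptotics of the free flow, the image of the measure $|u(t,x)|^2dx$ by $x\mapsto x/2t$ converges weakly to $|\hat u_+(\xi)|^2d\xi$, where the Fourier transform is unitary. By \eqref{tight}, the second moments converge as well, that is $\|xu(t)\|_2/2t\to\|\nabla u_+\|_2$. Since $b(t)\to0$, we obtain $\|\nabla u(t)\|_2\to\|\nabla u_+\|_2$. The weak convergence of $e^{-it\Delta}u(t)$ to $u_+$ in $H^1$ is therefore strong.
\end{proof}

\end{document}
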